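\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\FS}{\mathcal{FS}}
\newcommand{\FF}{\mathcal{FF}}
\newcommand{\Out}{\mathrm{Out}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}
\title[Uniform hyperbolicity]{Uniform hyperbolicity of disc, free splitting and free factor graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that the disc graphs of all handlebodies, and the free splitting and free factor graphs of all free groups, are hyperbolic with one constant, independent of genus and rank. The proof is a short surgery argument which is the same for discs and for splittings.
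\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}
The disc graph $\D(V)$ of a handlebody $V$ has a vertex for each isotopy class of essential curves on $\partial V$ which bound discs in $V$. Such curves are called \emph{meridians}, and edges record disjointness. The corresponding object for the free group $F_n$ is the \emph{free splitting graph} $\FS_n$, also known as the sphere graph. Its vertices are the one-edge free splittings of $F_n$, and edges record the existence of a common refinement. The \emph{free factor graph} $\FF_n$ has conjugacy classes of proper nontrivial free factors as vertices, and edges given by inclusion.

A geodesic space is \emph{$\delta$--hyperbolic} if each side of any geodesic triangle lies in the $\delta$--neighbourhood of the other two. We prove the following.

\begin{theorem}\label{thm:intro-discs}
There is a number $\delta$ so that the disc graph of every handlebody, and of every compression body, is $\delta$--hyperbolic.
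\end{theorem}

\begin{theorem}\label{thm:intro-free}
There is a number $\delta$ so that
\begin{enumerate}[i)]
\item the free splitting graph $\FS_n$ is $\delta$--hyperbolic for all $n\geq 2$, and
\item the free factor graph $\FF_n$ is $\delta$--hyperbolic for all $n\geq 3$.
\end{enumerate}
\end{theorem}

These graphs serve the handlebody group and $\Out(F_n)$ as substitutes for the curve graph of a surface, whose hyperbolicity is due to Masur and Minsky \cite{MM}. That each of them is hyperbolic is a major theorem in its own right. For disc graphs it was proved by Masur and Schleimer \cite{MS}, and again by Hamenst\"adt \cite{Ham1}. For $\FS_n$ it was proved by Handel and Mosher \cite{HM1}, with later proofs in \cite{BF2,HiHo}. For $\FF_n$ it was proved by Bestvina and Feighn \cite{BF1}; see also \cite{KR}. As far as we know, all of these arguments yield constants which depend on the genus or the rank.

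Curve graphs, on the other hand, are known to be uniformly hyperbolic \cite{Aou,Bow,CRS,HPW}. Ng and Schleimer asked whether the same holds for disc graphs \cite[Problem~4]{AHHW}, and Theorem~\ref{thm:intro-discs} answers their question. For $\FS_n$, the closest uniform result we are aware of is the theorem of Clay, Qing and Rafi \cite{CQR} that surgery paths with the same endpoints fellow travel. Our proofs do not use any of the hyperbolicity theorems above.

\smallskip
The starting point for this article is the work of Hensel \cite{Hen}, who uses disc surgery to show that stabilisers in the handlebody group behave like those in $\Out(F_n)$ \cite{HM2}. Stabilisers of meridians and free splittings are undistorted, whereas stabilisers of primitive elements are exponentially distorted once the genus or rank is at least three. Our argument shows that the subsets of the graphs which these distorted subgroups preserve are nevertheless uniformly quasiconvex.

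\begin{proposition}\label{prop:intro-quasiconvex}
There is a number $R$, independent of genus and rank, so that the following sets are $R$--quasiconvex:
\begin{enumerate}[i)]
\item the set of meridians in $\D(V)$ disjoint from a given curve on $\partial V$,
\item the set of splittings in $\FS_n$ in which a given nontrivial element of $F_n$ is elliptic.
\end{enumerate}
\end{proposition}

\medskip
The proofs use \emph{bicorns}, which are meridians or splittings assembled from one piece of each of two given ones. For arcs and curves on surfaces, this idea goes back to Hensel, Przytycki and Webb \cite{HPW} and to Przytycki and Sisto \cite{PS}, who check directly that triangles of bicorns are thin. That check does not carry over to our setting, since every available surgery by a third disc may involve both halves of the bicorn.

Instead, we fix a target $c$, and carry a bicorn formed with $c$ along a path in the graph. The key point, Proposition~\ref{prop:transfer}, is that $K$ steps along the path move a distant bicorn by only about $\log K$. The reason is that the relevant intersection number can be made to grow by at most $4$ in each step, while distance is at most logarithmic in intersection number. Contraction of paths towards a target is also the theme of \cite{MM,HM1,HiHo}, but here no count of edges or branches enters, which is why the constants are uniform.

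Section~\ref{sec:bicorns} establishes a short list of properties of bicorns in the two settings. Section~\ref{sec:hyp} deduces hyperbolicity from that list alone. Quasiconvexity and the free factor graph are treated in Section~\ref{sec:qc}.

\section{Preliminaries}
\label{sec:prereqs}
Here we fix notation and recall the basic surgery operation in both settings. Distance in any of our graphs is denoted by $d$.

\subsection{Meridians and Waves}
We work in slightly greater generality than stated above. Let $M$ be an orientable $3$--manifold, and let $S\subset\partial M$ be a compact connected subsurface with $\chi(S)<0$. We assume that no component of $\partial S$ is null-homotopic in $M$. A \emph{meridian} is a simple closed curve in $S$ which is null-homotopic in $M$ but not in $S$. By assumption it is not boundary parallel. The graph $\D(M,S)$ has isotopy classes of meridians as vertices, joined by an edge if they have disjoint representatives. For Theorem~\ref{thm:intro-discs} we take $S$ to be the (outer) boundary; in genus at most one there is nothing to prove.

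We write $i(x,y)$ for the geometric intersection number. If $x,y$ are in minimal position, then a simple closed curve consisting of one arc of $x$ and one arc of $y$ is never null-homotopic in $S$. This is the bigon criterion, see \cite[Section~1.2]{FM}.

Let $\hat S$ be a component of the preimage of $S$ in the universal cover of $M$. Suppose that $y\subset S$ is a simple closed curve which is null-homotopic in $M$. By Dehn's lemma $y$ bounds an embedded disc, and each lift of that disc separates the universal cover. Hence the lifts of $y$ are disjoint separating curves in $\hat S$, and their dual graph is a tree.

A \emph{wave with respect to $y$} is an arc which meets $y$ exactly in its endpoints, and whose lifts have both endpoints on a single lift of $y$. A wave leaves and returns to $y$ on the same side. Together with either of the two arcs of $y$ between its endpoints, it forms a simple closed curve which is null-homotopic in $M$ and can be isotoped off $y$.

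\begin{lemma}\label{lem:waves}
Let $y,w\subset S$ be transverse simple closed curves which are null-homotopic in $M$. If $w$ meets $y$, then $w$ contains a wave with respect to $y$. If $\alpha\subset w$ is an arc containing more than half of the points of $w\cap y$, then $\alpha$ contains such a wave.
\end{lemma}
\begin{proof}
A lift of $w$ defines a closed edge path in the dual tree, and waves correspond to backtracks. A path without backtracks is a geodesic, so it makes up at most half of any closed path containing it.
\end{proof}

\begin{lemma}\label{lem:log-discs}
For meridians $x,y$ we have $d(x,y)\leq\log_2(i(x,y)+2)$.
\end{lemma}
\begin{proof}
This is clear if $i(x,y)=0$. Otherwise, put the curves in minimal position and choose a wave in $y$ with respect to $x$. It defines two curves $x^+,x^-$ disjoint from $x$, which are meridians by the bigon criterion. They satisfy $i(x^+,y)+i(x^-,y)\leq i(x,y)-2$. Replacing $x$ by one of them therefore at least halves $i(x,y)+2$, and we conclude by induction.
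\end{proof}

\subsection{Splittings and Walls}
Let $F=F_n$ with $n\geq 2$. A \emph{wall} is a partition of $\partial F$ into two nonempty clopen sets, its \emph{sides}. Two walls \emph{cross} if each side of one meets each side of the other. Clopen sets are finite unions of cylinders. Consequently, only finitely many translates of a wall cross a given wall or lie between two given walls. Furthermore, the stabiliser of a wall in $F$ is trivial.

Each edge of the Bass--Serre tree of a free splitting defines a wall. This identifies the vertices of $\FS_n$ with the $F$--orbits of walls no two of which cross. Two distinct vertices are adjacent exactly if no wall of one crosses a wall of the other. We refer to \cite[Chapter~II]{DD} and \cite[Section~2]{SS} for these standard facts. We denote by $i(x,y)$ the number of walls of $y$ which cross a fixed wall of $x$.

As a substitute for minimal position we use a cube complex. Given a finite list of splittings, the Sageev construction \cite{Sag} yields a finite-dimensional $\mathrm{CAT}(0)$ cube complex $X$ with an $F$--action, whose hyperplanes correspond to the walls of these splittings. If a splitting is listed several times, we subdivide $X$ so that each entry of the list has its own orbit of parallel hyperplanes. We need the following properties.
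\begin{itemize}
\item Two distinct hyperplanes meet exactly if their walls cross. Two open half-spaces meet if the corresponding subsets of $\partial F$ do.
\item Hyperplanes and half-spaces are convex. Finitely many hyperplanes, or open half-spaces, which meet pairwise have a common point.
\end{itemize}
By a \emph{side} of a hyperplane we mean a closed half-space. If $Z$ is a connected set disjoint from the hyperplane $H$, then $H(Z)$ denotes the side of $H$ which does \emph{not} contain $Z$. Observe that if $H_1\subset H(Z)$ is a hyperplane disjoint from $H$, then $H_1(Z)\subsetneq H(Z)$.

A \emph{corner} is a set $Q=H_1^+\cap H_2^+$, where $H_1^+,H_2^+$ are sides of two crossing hyperplanes $H_1, H_2$. Its \emph{frontier} is the connected set
\[ \partial Q=(H_1\cap H_2^+)\cup(H_2\cap H_1^+). \]
The intersection of the two corresponding subsets of $\partial F$ is a side of a wall, the \emph{wall of $Q$}. We also regard a side of a single hyperplane as a corner, whose frontier is that hyperplane.

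\begin{lemma}\label{lem:corners}
If two corners have disjoint frontiers, then their walls do not cross.
\end{lemma}
\begin{proof}
Call the corners $Q,Q'$. The set $X\setminus\partial Q$ has two components, the interior of $Q$ and $X\setminus Q$. Let $U$ be the one which does not contain $\partial Q'$, and define $U'$ symmetrically. The connected set $U\cup\partial Q$ misses $\partial Q'$ and contains $\partial Q$, so it is disjoint from $U'$.

Each of $U,U'$ is an intersection or a union of at most two open half-spaces. Suppose the corresponding subsets of $\partial F$ had a common point. Then we would find at most four open half-spaces which meet pairwise, and whose intersection is contained in $U\cap U'=\emptyset$. This is impossible.
\end{proof}

We call a corner $Q$ \emph{embedded} if $\partial Q\cap g\,\partial Q=\emptyset$ for all $g\neq 1$. By Lemma~\ref{lem:corners}, an embedded corner defines a vertex of $\FS_n$.

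\begin{lemma}\label{lem:log-splittings}
Suppose that $x,y$ are entries of the list with $i(x,y)>0$. Then there is an embedded corner formed by a hyperplane of $x$ and a hyperplane of $y$, whose splitting $x'$ satisfies
\[ d(x,x')\leq 1\quad\text{and}\quad i(x',y)+1\leq \tfrac12\,(i(x,y)+1). \]
In particular, $d(x,y)\leq\log_2(2\,i(x,y)+2)$ for all splittings $x,y$.
\end{lemma}
\begin{proof}
Fix a hyperplane $C$ of $y$, with sides $C^\pm$. Among the sides of the hyperplanes of $x$ which cross $C$, choose a minimal one $H^+$. Then $C\cap H^+$ meets no hyperplane of $x$ other than $H$. Hence the two corners $H^+\cap C^\pm$ are embedded, and their frontiers miss all other hyperplanes of $x$. Their walls cross neither the wall of $H$ nor that of $C$. So the resulting splittings $x^\pm$ satisfy $d(x,x^\pm)\leq1$. A hyperplane $gC\neq C$ meets at most one of the two frontiers, and only if it crosses $H$. Thus $i(x^+,y)+i(x^-,y)\leq i(x,y)-1$. The last statement follows by induction.
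\end{proof}

\section{Bicorns}
\label{sec:bicorns}
From now on, $\G$ denotes one of the graphs $\D(M,S)$ or $\FS_n$. In this section we fix a finite list of vertices $x_0,x_1,\ldots$ of $\G$, and one further entry $c$, called the \emph{target}. Repetitions are allowed.

\subsection{Definitions and basic properties}
In the case of meridians, we represent the entries by transverse curves which are pairwise in minimal position and have no triple points. In particular, entries at distance at most $1$ are represented by disjoint curves.

\begin{definition}[Meridians]
A \emph{bicorn on $x_i$} is a pair $(a,\gamma)$ of arcs $a\subset x_i$ and $\gamma\subset c$ which have the same two endpoints and are otherwise disjoint. We require that $a$ leaves $c$ on the same side at both ends, and that $a\cup\gamma$ is null-homotopic in $M$.

If $(b,\Gamma)$ is a bicorn on another entry, we put $a\cdot b=|a\cap b|$. If it is any bicorn, we let $a\cdot\Gamma$ be the number of interior points of $a$ which lie on $\Gamma$.
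\end{definition}

In the case of splittings, we use the cube complex $X$ of the list, and fix a hyperplane $C$ of $c$.

\begin{definition}[Splittings]
A \emph{bicorn on $x_i$} is an embedded corner $H^+\cap C^+$, where $H$ is a hyperplane of $x_i$ and $C^+$ is a side of $C$. We record it by the pair $(a,\gamma)$, where $a=H\cap C^+$ and $\gamma=C\cap H^+$.

If $(b,\Gamma)$ is a bicorn on another entry, we let $a\cdot b$ be the number of $g\in F$ so that $ga$ meets $b$. If it is any bicorn, we let $a\cdot\Gamma$ be the number of $g\neq1$ so that $ga$ meets $\Gamma$.
\end{definition}

In both cases we call $a$ the \emph{arm} and $\gamma$ the \emph{base}. A bicorn defines a vertex of $\G$, which we denote by the same letter. We also admit the \emph{trivial bicorn} $(x_i,\emptyset)$. For splittings its arm $a$ is a whole hyperplane of $x_i$, and $g=1$ is then counted in $a\cdot\Gamma$ as well.

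For splittings, inclusion of arms is meant up to translation. Note that if $a,a'$ are arms of nontrivial bicorns and $a'\subsetneq ga$, then $g\neq 1$ and $a'$ is disjoint from $gC$. With this in mind, the following facts are immediate in both settings, and we use them without comment.
\begin{itemize}
\item The numbers $a\cdot b$ and $a\cdot\Gamma$ do not increase if arms or bases are replaced by smaller ones.
\item Every bicorn $(a,\gamma)$ satisfies $a\cdot\gamma=0$.
\item If $a,b$ are arms on entries at distance at most $1$, then $a\cdot b=0$.
\item There are finitely many nontrivial bicorns, and there is none on $x_i$ if $d(x_i,c)\leq1$.
\end{itemize}

The next proposition contains everything else that we need. Put
\[ \lambda(t)=\log_2(2t+4), \]
so that $\lambda(0)=2$ and $\lambda(2)=3$.

\begin{proposition}\label{prop:bicorns}
Let $y=(a,\gamma)$ and $w=(b,\Gamma)$ be bicorns on different entries $x_i$ and $x_j$. In parts ii)--iv), assume that $b\cdot\gamma=0$.
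\begin{enumerate}[i)]
\item We have $d(y,w)\leq\lambda(a\cdot b+a\cdot\Gamma+b\cdot\gamma)$.
\item If $d(x_i,x_j)\leq1$ and $a\cdot\Gamma>2$, then there is a nontrivial bicorn $(a',\gamma')$ on $x_i$ with $a'\subset a$, $\gamma'\subsetneq\Gamma$ and $a'\cdot\Gamma=0$.
\item If $a\cdot\Gamma>a\cdot b+2$, then there is a nontrivial bicorn $y'=(a',\gamma')$ on $x_i$ with $a'\subset a$, $\gamma'\subset\Gamma$, $a'\cdot\Gamma<a\cdot\Gamma$ and $d(y,y')\leq2$.
\item If $y,w$ are nontrivial and $a\cdot b>a\cdot\Gamma+2$, then there is a vertex $m$ of $\G$ so that every bicorn $v=(e,\epsilon)$ on a third entry satisfies
\[ d(m,v)\leq\lambda(a\cdot e+a\cdot\epsilon+b\cdot e+b\cdot\epsilon). \]
\item If $d(x_i,c)\geq2$, then there is a bicorn $z$ on $x_i$ with $d(z,c)\leq1$.
\end{enumerate}
\end{proposition}

Before the proof, we note what happens when part~iii) is applied as often as possible.

\begin{corollary}\label{cor:descent}
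Let $y=(a,\gamma)$ and $w=(b,\Gamma)$ be bicorns on different entries, with $b\cdot\gamma=0$ and $a\cdot b\leq k$. Then there are bicorns $y=y_0,y_1,\ldots,y_r$ on the same entry as $y$, with the following properties.
\begin{enumerate}[i)]
\item For $s\geq1$, the bicorn $y_s$ is nontrivial, its arm lies in $a$, its base lies in $\Gamma$, and $d(y_{s-1},y_s)\leq2$.
\item The arm $a_r$ of $y_r$ satisfies $a_r\cdot\Gamma\leq k+2$, and $d(y_r,w)\leq\lambda(2k+2)$.
\end{enumerate}
\end{corollary}
\begin{proof}
Any base $\gamma'\subset\Gamma$ satisfies $b\cdot\gamma'=0$. Hence Proposition~\ref{prop:bicorns}~iii) can be repeated until $a_r\cdot\Gamma\leq a_r\cdot b+2\leq k+2$. The distance bound then follows from Proposition~\ref{prop:bicorns}~i).
\end{proof}
We call such a sequence a \emph{descent of $y$ along $w$}.

\subsection{The case of meridians}
\begin{proof}[Proof of Proposition~\ref{prop:bicorns} for $\D(M,S)$]
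Let $\bar y$ be the simple closed curve obtained from $a\cup\gamma$ by sliding $\gamma$ slightly off $c$, to the side on which $a$ lies. This shortens $a$ a little. If $y$ is trivial, put $\bar y=x_i$. The curve $\bar y$ is transverse to $w=b\cup\Gamma$, and the intersection consists of
\begin{itemize}
\item the $a\cdot b$ points of $a\cap b$,
\item the $a\cdot\Gamma$ interior points of $a$ on $\Gamma$,
\item $b\cdot\gamma$ points where the interior of $b$ crosses $\gamma$ and hence its copy, and
\item at most two \emph{extra points} on the copy of $\gamma$, next to the endpoints of $b$.
\end{itemize}

i) By the list above, $i(y,w)\leq a\cdot b+a\cdot\Gamma+b\cdot\gamma+2$. Now apply Lemma~\ref{lem:log-discs}.

ii) Here $a\cdot b=b\cdot\gamma=0$. So more than half of the points of $\bar y\cap w$ lie on $a$. By Lemma~\ref{lem:waves}, $a$ contains a wave $a'$ with respect to $w$. Its endpoints are interior points of $\Gamma$. If $\gamma'\subset\Gamma$ is the arc between them, then $(a',\gamma')$ is as required.

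iii) Now more than half of the points of $\bar y\cap w$ lie on $\Gamma$. So $\Gamma$ contains a wave $\gamma'$ with respect to $\bar y$, whose endpoints are interior points of $a$. Let $a'\subset a$ be an arc between them. Since $\gamma'$ is a wave, $x_i$ crosses $c$ with opposite signs at these two points. Thus $a'$ leaves $c$ on the same side at both ends, and $(a',\gamma')$ is a bicorn. It can be isotoped off $\bar y$, and $a'\cdot\Gamma\leq a\cdot\Gamma-2$.

iv) Trim the ends of $b$ so as to remove the extra points. The remaining arc contains more than half of the points of $\bar y\cap w$, and all of those lie on $a$. So $b$ contains a wave with both endpoints on $a$. Let $m$ be its union with the subarc of $a$ between these endpoints. As $x_i,x_j$ are in minimal position, $m$ is a meridian. It lies in the union of the interiors of $a$ and $b$, and so $i(m,v)\leq a\cdot e+a\cdot\epsilon+b\cdot e+b\cdot\epsilon$. Apply Lemma~\ref{lem:log-discs}.

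v) Take a wave in $x_i$ with respect to $c$, and close it up with an arc of $c$.
\end{proof}

\begin{remark}
If a component of $\partial S$ were null-homotopic in $M$, then bicorns could be boundary parallel. Our assumption on $\partial S$ cannot be dropped, since disc graphs of handlebodies with spots need not be hyperbolic \cite{Ham2}.
\end{remark}

\subsection{The case of splittings}
\begin{proof}[Proof of Proposition~\ref{prop:bicorns} for $\FS_n$]
Let $H\supset a$ and $J\supset b$ be the hyperplanes of the two arms. For nontrivial $y$ we write $a=H\cap C^+$. For nontrivial $w$ we write $\Gamma=C\cap J^+$. Note that $H\cap C\subset\gamma$, and that $J\cap C\subset b\cap\Gamma$.

i) For $g\neq1$, the sets $g\gamma$ and $\Gamma$ lie in disjoint hyperplanes. So there are at most $a\cdot b+a\cdot\Gamma+b\cdot\gamma+1$ elements $g$ for which $g(a\cup\gamma)$ meets $b\cup\Gamma$. By Lemma~\ref{lem:corners} this bounds $i(y,w)$, and we apply Lemma~\ref{lem:log-splittings}.

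\smallskip
ii) Consider all $g\neq1$ so that $g\Gamma$ meets $a$, and among the sides $(gC)(C)$ choose a minimal one $P$. If $y$ is trivial, allow every $g$ with $g\Gamma\cap a\neq\emptyset$ and both sides of $gC$ instead. Put $a'=H\cap P\subset a$. By minimality, $a'$ meets no translate of $\Gamma$ other than $g\Gamma$.

The hyperplane $H$ meets $g\Gamma$ and is disjoint from $gJ$, so it lies in the interior of $gJ^+$. Hence $\gamma'=gC\cap H(gJ)$ is properly contained in $g\Gamma$. It follows that the corner $P\cap H(gJ)$, whose frontier is $a'\cup\gamma'$, is embedded. Its translate by $g^{-1}$ is the required bicorn.

\smallskip
iii) Let $g$ be one of the elements counted by $a\cdot\Gamma$. Then $gH\cap C\subset ga$; indeed, if $y$ is nontrivial, then $C$ is disjoint from $gC$ and meets $ga$, so $C\subset gC^+$. If $gH$ crosses $J$, then $gH,J,C$ have a common point, which lies in $ga\cap b$. This happens for at most $a\cdot b$ elements $g$. So there is a counted $g$ for which $gH$ is disjoint from $J$. Choose it so that $P=(gH)(J)$ is minimal. As $gH$ meets $\Gamma$, we have $P\subset J^+$.

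Let $C'=C(gC)$, or either side of $C$ if $y$ is trivial, and put
\[ a'=gH\cap C'\subset ga,\qquad \gamma'=C\cap P\subset\Gamma. \]
By minimality, a translate $fa$ can meet $\gamma'$ only if $f=g$, or if $y$ is nontrivial and $f=1$. In the second case, the translate of $a'$ which lies in $a$ is disjoint from $C$. Hence $\gamma'$ meets no translate of $a'$ except $a'$ itself, and $y'=(a',\gamma')$ is a bicorn.

The map $f\mapsto fg$ injects the elements counted by $a'\cdot\Gamma$ into those counted by $a\cdot\Gamma$, and its image misses $g$. Thus $a'\cdot\Gamma<a\cdot\Gamma$. Finally, for $f\notin\{1,g\}$ each of $fa,f\gamma$ is disjoint from each of $a',\gamma'$. So $i(y,y')\leq2$, and Lemma~\ref{lem:log-splittings} gives $d(y,y')\leq2$.

\smallskip
iv) Suppose that $g\neq1$ and that $ga$ meets $b$. The convex set $gH\cap b$ is disjoint from $gC$, because $gH\cap gC\subset g\gamma$ and $b\cdot\gamma=0$. Therefore
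\[ gH\cap b\subset ga. \]
If $gH$ crosses $C$, then a common point of $gH,J,C$ lies in $ga\cap\Gamma$, and so $g$ is counted by $a\cdot\Gamma$. Since $a\cdot b>a\cdot\Gamma+1$, there is a $g$ so that $ga$ meets $b$ and $gH$ is disjoint from $C$. Choose it so that $P=(gH)(C)$ is minimal, and put $b''=J\cap P$. This is a subset of $b$ which is disjoint from $C$. By minimality, it meets no translate of $a$ other than $ga$.

As $gH$ is disjoint from $C$, we have $gH\cap J=gH\cap b$, and this set misses $gC$. So $J$ does not cross $gC$, since otherwise $gH,J,gC$ would have a common point. Hence $a''=gH\cap J(gC)$ is defined. It is a subset of $ga$ which is disjoint from $gC$.

The corner $P\cap J(gC)$ has frontier $a''\cup b''$, and is therefore embedded. Let $m$ be its splitting. At most $a\cdot e+a\cdot\epsilon+b\cdot e+b\cdot\epsilon$ translates of $e\cup\epsilon$ meet $a''\cup b''$. Apply Lemmas~\ref{lem:corners} and~\ref{lem:log-splittings}.

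\smallskip
v) This is Lemma~\ref{lem:log-splittings} for $x=c$ and $y=x_i$.
\end{proof}

\section{Hyperbolicity}
\label{sec:hyp}
The goal of this section is the following theorem, which contains Theorem~\ref{thm:intro-discs} and Theorem~\ref{thm:intro-free}~i).

\begin{theorem}\label{thm:main}
There is a number $\delta$ so that all of the graphs $\D(M,S)$ and $\FS_n$ are $\delta$--hyperbolic.
\end{theorem}

\subsection{Carrying a bicorn along a path}
We keep the setup of Section~\ref{sec:bicorns}.

\begin{proposition}\label{prop:transfer}
Let $K\geq2$ be an integer, and put $\ell=\lambda(8K)$ and $D=K(2\ell+4)$. Suppose that $x_0,\ldots,x_K$ are different entries of the list with $d(x_j,x_{j+1})\leq1$ for all $j$. Let $z=(a_0,\gamma_0)$ be a bicorn on $x_0$ with $d(x_0,z)\geq D$.

Then there is a nontrivial bicorn $z'$ on $x_K$ whose base is properly contained in $\gamma_0$, and which satisfies $d(z,z')\leq\ell+2$.
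\end{proposition}

The proof keeps track of a bicorn $u$ on $x_1$ and a bicorn $v$ on $x_j$ which intersect little. To pass from $x_j$ to $x_{j+1}$, we move $v$ a definite distance towards $z$, reaching a bicorn $w$. We then choose pieces of $x_1$ and $x_{j+1}$ which almost avoid both $v$ and $w$. If these pieces intersected much, they would combine to a vertex close to both $v$ and $w$.

\begin{proof}
For $j=2,\ldots,K$ we construct bicorns $u=(a,\gamma)$ on $x_1$ and $v=(b,\beta)$ on $x_j$. With $k=4(j-2)$, they will have the following properties.
\begin{enumerate}[(a)]
\item The bases $\gamma$ and $\beta$ are contained in $\gamma_0$.
\item We have $b\cdot\gamma=0$, $a\cdot b\leq k$ and $a\cdot\beta\leq k$.
\item We have $d(x_0,v)\leq2+(j-2)(2\ell+4)$.
\end{enumerate}
For $j=2$ the trivial bicorns on $x_1$ and $x_2$ will do. Suppose that $u,v$ have been found for some $j\leq K$. Note that $\lambda(2k+2)\leq\ell$ and $\ell\geq3$. From (b), (c) and Proposition~\ref{prop:bicorns}~i) we obtain
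\begin{equation}\label{eq:uvz}
d(u,v)\leq\ell\qquad\text{and}\qquad d(v,z)\geq4\ell+6.
\end{equation}

\smallskip\noindent\textbf{Step 1: From $v$ to $z$.}
We have $a\cdot a_0=0$, and $a_0\cdot\gamma=0$ by (a). If $a\cdot\gamma_0\leq2$, then $d(u,z)\leq3$, contradicting \eqref{eq:uvz}. So Proposition~\ref{prop:bicorns}~ii) yields a bicorn $z^*=(a^*,\gamma^*)$ on $x_1$ with
\[ a^*\subset a,\qquad\gamma^*\subsetneq\gamma_0,\qquad a^*\cdot\gamma_0=0. \]
In particular $d(z^*,z)\leq\lambda(0)=2$.

Since $a^*\cdot\beta=0$ and $b\cdot a^*\leq k$, there is a descent $v=v_0,\ldots,v_r$ of $v$ along $z^*$. It satisfies $d(v_r,z)\leq\ell+2$. By \eqref{eq:uvz} we have $d(v,v_r)>2\ell$, and so $r\geq1$. If $j=K$, then $z'=v_r$ is as claimed in the proposition.

Assume now that $j<K$. Let $w=(b',\Gamma)$ be the first of the $v_s$ whose distance from $v$ exceeds $2\ell$. Then $b'\subset b$, $\Gamma\subset\gamma_0$, and
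\begin{equation}\label{eq:vw}
2\ell<d(v,w)\leq2\ell+2.
\end{equation}

\smallskip\noindent\textbf{Step 2: The new bicorn on $x_1$.}
By (b) we have $b'\cdot\gamma=0$ and $a\cdot b'\leq k$. Let $u'=(a',\gamma')$ be the last term of a descent of $u$ along $w$. Then $a'\subset a$ and $d(u',w)\leq\ell$. On the other hand, $d(u,w)>\ell$ by \eqref{eq:uvz} and \eqref{eq:vw}. So the descent has at least one step, and we obtain
\begin{equation}\label{eq:u}
\gamma'\subset\Gamma,\qquad a'\cdot\Gamma\leq k+2.
\end{equation}

\smallskip\noindent\textbf{Step 3: The new bicorn on $x_{j+1}$.}
There is a bicorn $v^+=(e,\epsilon)$ on $x_{j+1}$ with $\epsilon\subset\beta$ and $e\cdot\beta\leq2$. Namely, either the trivial bicorn has these properties, or we can apply Proposition~\ref{prop:bicorns}~ii) to it and $v$. As $e\cdot b=0$ and $b\cdot\epsilon=0$, we have $d(v^+,v)\leq3$.

Likewise $e\cdot b'=0$ and $b'\cdot\epsilon=0$. If $e\cdot\Gamma\leq2$, then $d(v^+,w)\leq3$ and hence $d(v,w)\leq6$, contradicting \eqref{eq:vw}. So we can apply Proposition~\ref{prop:bicorns}~ii) to $v^+$ and $w$. This gives a nontrivial bicorn $v'=(e',\epsilon')$ on $x_{j+1}$ with
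\begin{equation}\label{eq:v}
\epsilon'\subset\Gamma,\qquad e'\cdot\Gamma=0,\qquad e'\cdot\beta\leq2,\qquad e'\cdot b=0.
\end{equation}
In particular $d(v',w)\leq2$.

\smallskip\noindent\textbf{Step 4: The induction hypothesis for $u',v'$.}
Property (a) holds since $\Gamma\subset\gamma_0$, and (c) holds since $d(v,v')\leq2\ell+4$. By \eqref{eq:u} and \eqref{eq:v} we have $e'\cdot\gamma'=0$ and $a'\cdot\epsilon'\leq k+2$. It remains to show that $a'\cdot e'\leq k+4$.

Suppose not. Then $a'\cdot e'>a'\cdot\epsilon'+2$, and Proposition~\ref{prop:bicorns}~iv) applies to $u'$ and $v'$. Let $m$ be the resulting vertex. Both $v$ and $w$ are bicorns on the third entry $x_j$. Using (b), \eqref{eq:u} and \eqref{eq:v}, we find
\begin{align*}
d(m,v)&\leq\lambda(a'\cdot b+a'\cdot\beta+e'\cdot b+e'\cdot\beta)\leq\lambda(2k+2)\leq\ell,\\
d(m,w)&\leq\lambda(a'\cdot b'+a'\cdot\Gamma+e'\cdot b'+e'\cdot\Gamma)\leq\lambda(2k+2)\leq\ell.
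\end{align*}
This contradicts \eqref{eq:vw}, and the induction is complete.
\end{proof}

As $\ell$ is logarithmic in $K$, we can fix $K$ once and for all so that
\[ \rho:=\ell+2\leq K/36. \]
From now on $K$, $\rho$ and $D$ are absolute constants.

\subsection{Proof of hyperbolicity}
Choose an integer $N$ with $(N-1)(K-\rho)>6D$, and put $L=2NK$.

\begin{proposition}\label{prop:shortcut}
Every closed edge path in $\G$ of length greater than $L$ has a subpath of length at most $L$ which is not a geodesic.
\end{proposition}
\begin{proof}
Suppose that $(x_j)$ is a counterexample, indexed cyclically. We use its vertices as our list, and a further copy of $x_L$ as the target $c$. Then $d(x_0,c)=L$. By Proposition~\ref{prop:bicorns}~v), some bicorn on $x_0$ has distance at least $L-1\geq3D$ from $x_0$.

Consider all bicorns, on all entries $x_j$, which have distance at least $3D$ from their entry. Choose one, $z_0$, whose base is minimal with respect to inclusion. After renumbering, $z_0$ is a bicorn on $x_0$.

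As long as $d(x_{sK},z_s)\geq D$, Proposition~\ref{prop:transfer} produces a bicorn $z_{s+1}$ on $x_{(s+1)K}$ with a strictly smaller base and with $d(z_s,z_{s+1})\leq\rho$. By the choice of $z_0$, we have $d(x_{sK},z_s)<3D$ for $s\geq1$. If $z_N$ were defined, we would get
\[ (N-1)K=d(x_K,x_{NK})\leq6D+(N-1)\rho, \]
contrary to the choice of $N$. So there is a $p<N$ with $d(x_{pK},z_p)<D$. In other words,
\[ d(z_0,x_{pK})<D+p\rho. \]
Since $d(x_0,z_0)\geq3D$, this forces $p(K+\rho)>2D$.

Following the path in the opposite direction, we find in the same way a $q<N$ with $d(z_0,x_{-qK})<D+q\rho$ and $q(K+\rho)>2D$. The subpath from $x_{-qK}$ to $x_{pK}$ has length at most $L$, and so
\[ (p+q)K=d(x_{-qK},x_{pK})<2D+(p+q)\rho. \]
But $(p+q)(K-\rho)\geq\frac12(p+q)(K+\rho)>2D$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The graph $\G$ is connected by Lemmas~\ref{lem:log-discs} and~\ref{lem:log-splittings}. By Proposition~\ref{prop:shortcut}, any closed edge path of length greater than $L$ can be shortened by splitting off a loop of length at most $2L$. Hence a closed edge path of length $t$ can be filled with at most $t$ loops of length at most $2L$. A geodesic space which satisfies a linear coarse isoperimetric inequality is hyperbolic, with a constant depending only on the constants in that inequality \cite[Theorem~III.H.2.9]{BH}. As $L$ does not depend on $\G$, the theorem follows.
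\end{proof}

\section{Quasiconvexity and Free Factors}
\label{sec:qc}
In this section we prove Proposition~\ref{prop:intro-quasiconvex}, and use it to pass from $\FS_n$ to $\FF_n$.

\subsection{Sets closed under surgery}
We say that a set $A$ of vertices of $\G$ is \emph{closed under surgery} if, for any $x,c\in A$, all bicorns on $x$ with target $c$ lie in $A$.

\begin{proposition}\label{prop:quasiconvex}
If $A$ is closed under surgery, then every vertex of a geodesic with endpoints in $A$ has distance at most $R=6D+8$ from $A$.
\end{proposition}

We first compare bicorns to arbitrary paths.

\begin{lemma}\label{lem:near-path}
Let $x_0,\ldots,x_t$ be an edge path ending at the target $c$. Then every bicorn on $x_0$ has distance at most $D+t/36$ from a vertex of this path.
\end{lemma}
\begin{proof}
Extend the path by fewer than $K$ copies of $c$, so that its length is a multiple of $K$. Starting with the given bicorn $z_0$, apply Proposition~\ref{prop:transfer} repeatedly to obtain bicorns $z_s$ on $x_{sK}$. There is no nontrivial bicorn on a copy of $c$. So there is an $s$ with $sK\leq t$ and $d(x_{sK},z_s)<D$. Now use $d(z_0,z_s)\leq s\rho\leq t/36$.
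\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:quasiconvex}]
Let $\sigma$ be the geodesic, and let $p\in\sigma$ be a vertex whose distance $\mu$ from $A$ is maximal. Let $p^-,p^+$ be the vertices of $\sigma$ at distance $2\mu$ before and after $p$, or the endpoints of $\sigma$ if these are closer. Join $p^\pm$ by geodesics to closest points $y^\pm\in A$. Together with the segment of $\sigma$ from $p^-$ to $p^+$, this gives a path $\tau$ from $y^-$ to $y^+$ of length at most $6\mu$. Let $\tau^-,\tau^+$ be its parts before and after $p$, and put $r=D+\mu/6$.

We claim that there is a sequence in $A$ from $y^-$ to $y^+$, with consecutive terms at distance at most $4$, which stays within distance $r$ of $\tau$. This is clear if $d(y^-,y^+)\leq1$. Otherwise take $y^+$ as the target, and list the vertices of $\tau$ and a second copy of $y^-$. By Proposition~\ref{prop:bicorns}~v), there is a bicorn $w$ on the second copy with $d(w,y^+)\leq1$. A descent of the trivial bicorn on the first copy along $w$ ends within distance $3$ of $w$. Append $y^+$ to this descent. The claim now follows from Lemma~\ref{lem:near-path}.

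Hence there are $q^-\in\tau^-$ and $q^+\in\tau^+$ with $d(q^-,q^+)\leq2r+4$ and $d(q^-,A)\leq r$. If $q^-$ does not lie on $\sigma$, then $d(p^-,p)=2\mu$. In that case all of $\tau^+$ has distance at least $2\mu$ from $p^-$, and so $\mu\leq d(q^-,q^+)\leq2r+4$. The same applies with $q^+$ in place of $q^-$. Otherwise $p$ lies between $q^-$ and $q^+$ on $\sigma$, and
\[ \mu\leq d(p,q^-)+r\leq3r+4. \]
In all cases $\mu\leq3D+\mu/2+4$, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:intro-quasiconvex}]
It suffices to check that the two sets are closed under surgery. Suppose that $x,c$ are meridians in minimal position, and that the curve $\alpha$ can be isotoped off each of them. Then $\alpha$ can be isotoped off $x\cup c$, and hence off every bicorn.

A nontrivial element $g\in F$ is elliptic in a splitting exactly if no wall of the splitting separates the two fixed points of $g$ in $\partial F$. If neither of two walls separates these points, then the wall of a corner formed by them does not either.
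\end{proof}

\subsection{The free factor graph}
We use the following criterion of Kapovich and Rafi \cite[Section~2]{KR}. Let $Y$ be a graph obtained from a $\delta$--hyperbolic graph $\G$ by adding edges. Suppose that every geodesic of $\G$ whose endpoints are adjacent in $Y$ has diameter at most $B$ in $Y$. Then $Y$ is hyperbolic, with a constant depending only on $\delta$ and $B$.

\begin{proof}[Proof of Theorem~\ref{thm:intro-free}~ii)]
Let $\E_n$ be the graph with the same vertices as $\FS_n$, in which two splittings are adjacent if some nontrivial element is elliptic in both. For $n\geq3$, every two-edge free splitting has a nontrivial vertex group. So $\E_n$ is obtained from $\FS_n$ by adding edges. By Proposition~\ref{prop:intro-quasiconvex}, the criterion applies with $B=2R+1$. Thus the graphs $\E_n$ are uniformly hyperbolic.

It remains to recall that $\E_n$ is quasi-isometric to $\FF_n$ with constants independent of $n$. Send a splitting to one of its nontrivial vertex groups. Two nontrivial vertex groups of the same splitting have distance at most $4$ in $\FF_n$, as each shares a primitive element with a common free factor of rank $2<n$. A nontrivial intersection of two free factors is a free factor. Hence adjacent vertices of $\E_n$ have images at distance at most $10$.

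In the other direction, send a free factor to a splitting in which it is elliptic. This map is $1$--Lipschitz. The two compositions move vertices by at most $1$ and $5$, respectively, which finishes the proof.
\end{proof}

The same criterion applies to the \emph{electrified disc graph} of a handlebody $V$, in which two meridians are adjacent if some essential curve on $\partial V$ is disjoint from both. This graph was shown to be hyperbolic in \cite{Ham1}. From Theorem~\ref{thm:intro-discs} and Proposition~\ref{prop:intro-quasiconvex}~i) we obtain:

\begin{corollary}
The electrified disc graphs of handlebodies are hyperbolic with a constant independent of the genus.
\end{corollary}

\end{document}
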